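# Fraïssé's conjecture is not provable in ATR₀

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fraïssé's conjecture (FRA), proved by Laver, says that the countable linear orders are well-quasi-ordered by embeddability. Shore showed in 1993 that FRA implies $\mathsf{ATR}_0$, and the converse has been open since. We show that the converse fails. FRA implies that the relativized Bachmann–Howard order $\vartheta(\varepsilon_{\Omega+X})$ is well-founded for every well-order $X$. Hence FRA is not provable even from full bar induction.

## 1. Introduction

FRA is the statement that for every sequence $A_0,A_1,\dots$ of countable linear orders there are $i<j$ such that $A_i$ embeds into $A_j$. Laver [8] proved it in 1971. Whether it is provable in $\mathsf{ATR}_0$ is a long-standing problem of reverse mathematics. A positive answer was conjectured by Clote [2]; see also [10, 11].

### Previous results

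- **Lower bound.** Shore [15] proved that FRA implies $\mathsf{ATR}_0$. With a correction by Freund and Manca [6], this holds over $\mathsf{RCA}_0$. It is still the lower bound recorded in the recent papers [4, 5].
- **Upper bound.** Montalbán [12] proved FRA in $\Pi^1_1\text{-}\mathsf{CA}_0$. Freund [4] proved it in a weaker theory $\Pi^1_1\text{-}\mathsf{CA}^\Gamma_0$. Freund, Kowalik and Manca [5] showed that this theory is equivalent over $\mathsf{ACA}_0$ to the statement that $\psi(\Gamma_{\Omega+X})$ is well-founded for every well-order $X$.
- **Bounded rank.** Marcone and Montalbán [9] showed that the linear orders of finite Hausdorff rank have maximal order type $\varphi_2(0)$. This is far below $\Gamma_0$, the proof-theoretic ordinal of $\mathsf{ATR}_0$.

### New results

Let $\vartheta_X=\vartheta(\varepsilon_{\Omega+X})$ be the notation system of Rathjen and Valencia Vizcaíno [13], recalled in Section 5. Let $\mathsf{BI}$ (bar induction) be $\mathsf{ACA}_0$ plus transfinite induction for all formulas of second-order arithmetic. This theory contains $\mathsf{ATR}_0$ [16, VII.2.19].

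**Theorem A.** *$\mathsf{RCA}_0+\mathrm{FRA}$ proves that $\vartheta_X$ is a well-order for every well-order $X$.*

**Corollary B.**

1. *Over $\mathsf{RCA}_0$, FRA implies that every set lies in a countable coded $\omega$-model of $\mathsf{BI}$.*
2. *FRA fails in some $\omega$-model of $\mathsf{BI}$. In particular, $\mathsf{ATR}_0$ does not prove FRA.*

**Theorem C.** *The countable scattered linear orders of Hausdorff rank less than $\omega^\omega$ have maximal order type at least the Bachmann–Howard ordinal.*

### Method

Barnes, Goh and Shore [1] showed that the gap between "$n$ copies for every $n$" and "infinitely many copies", which looks like a matter of compactness, carries great logical strength. We need none of their theorems, but two devices of their Section 4 for rays in graphs resemble ones we use for words along the branches of a tree.

The first is a counting step, which they take from Andreae. Once a finite part has been fixed, one asks for more copies than that part can spoil, so that some copy survives. The second is the cumulative coding in their lower bound. Later parts of the structure dominate earlier ones, so it does not matter how far ahead a solution jumps.

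Our new ingredient is that the numbers of copies are remembered and reused. A branch of one of our trees passes through finitely many stages, indexed by ordinal notations. After stage $s$ it chooses a number $\nu(s)$, which serves as an exponent at later stages. A homomorphism into another such tree must fix the target's numbers as the branch grows. We can therefore make $\nu(s)$ exceed everything that the target builds from numbers indexed below $s$. Finite exponents then behave like the ordinals that index them. For example, a repeated word $+^{\nu(a)}-^{\nu(b)}$ records the pair $(a,b)$.

### Conventions

Sections 2–5 take place in $\mathsf{ACA}_0$. All inductions there are on arithmetical statements with set parameters.

For a linear order $W$, let $2^W$ be the set of finite subsets of $W$, where $z<z'$ if the largest element of $z\triangle z'$ lies in $z'$. We use the theorem of Girard and Hirst that $\mathsf{ACA}_0$ proves that $2^W$ is a well-order whenever $W$ is ([7]; see [13, Theorem 1.1]).

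## 2. From signed trees to linear orders

A *signed tree* is a nonempty tree $T\subseteq\mathbb N^{<\mathbb N}$ with no infinite branch, together with a sign $+$ or $-$ at each node. A *homomorphism* $h:T\to T'$ is a sign-preserving map such that $t\subsetneq u$ implies $h(t)\subsetneq h(u)$.

The following lemma is due to Montalbán [10]. We include a proof for completeness.

**Lemma 2.1.** *From a signed tree $T$ one can uniformly compute a linear order $\operatorname{lin}(T)$ with the following property. If $\operatorname{lin}(T)$ embeds into $\operatorname{lin}(T')$, then there is a homomorphism $T\to T'$.*

*Proof.* Fix a computable map $\iota:\mathbb N\to\mathbb N\cup\{*\}$ that takes every value infinitely often. We define two kinds of finite sequences, *addresses* and *points*.

The empty sequence is an address, and its *type* is the root of $T$. Let $\sigma$ be an address of type $t$, and let $i\in\mathbb N$. If $\iota(i)\ne *$ and $t^\frown\iota(i)\in T$, then $\sigma^\frown i$ is an address of type $t^\frown\iota(i)$. Otherwise $\sigma^\frown i$ is a point. An address has the sign of its type. The addresses form a tree with no infinite branch.

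The elements of $\operatorname{lin}(T)$ are the points. Suppose $x\supseteq\sigma^\frown i$ and $y\supseteq\sigma^\frown j$ with $i<j$. Put $x<y$ if $\sigma$ has sign $+$, and $x>y$ otherwise. The points extending a given sequence form a convex set.

If $x\supseteq\sigma^\frown i$, call $i$ the *$\sigma$-index* of $x$. Every $i$ is the $\sigma$-index of some point. A *tail* of $\sigma$ is the set of points with $\sigma$-index at least $k$, for some $k$. Tails are infinite.

Let $f:\operatorname{lin}(T)\to\operatorname{lin}(T')$ be an embedding. Say that an address $\tau$ of $T'$ *captures* $\sigma$ if $f$ maps some tail of $\sigma$ to points extending $\tau$. The empty address captures $\sigma$, and any two addresses capturing $\sigma$ are comparable. So there is a longest one, $g(\sigma)$. The function $g$ is arithmetically definable.

Fix $\sigma$, put $\tau=g(\sigma)$, and choose a point $x_i$ of $\sigma$-index $i$ for each $i$. For large $i$, let $j_i$ be the $\tau$-index of $f(x_i)$. The sequence $(j_i)$ is nondecreasing if $\sigma$ and $\tau$ have the same sign, and nonincreasing otherwise.

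Suppose it were eventually equal to $j$. By convexity, a tail of $\sigma$ would be mapped to points extending $\tau^\frown j$. Since tails are infinite, $\tau^\frown j$ would be an address capturing $\sigma$, contrary to the choice of $\tau$. Hence
$$\sigma\text{ and }g(\sigma)\text{ have the same sign, and }j_i\to\infty. \tag{1}$$

Now let $i$ be large and suppose that $\sigma^\frown i$ is an address. All points extending it lie between $x_{i-1}$ and $x_{i+1}$. Their images therefore extend $\tau$ and have bounded $\tau$-index. Thus $\tau$ captures $\sigma^\frown i$, while (1) applied to $\sigma^\frown i$ shows that $g(\sigma^\frown i)\ne\tau$. So $g(\sigma^\frown i)\supsetneq g(\sigma)$.

We can now choose an address $\sigma_t$ of type $t$ for each $t\in T$. Start with the empty address. For $t^\frown n\in T$, put $\sigma_{t^\frown n}=\sigma_t{}^\frown i$, where $i$ is least with $\iota(i)=n$ and $g(\sigma_t{}^\frown i)\supsetneq g(\sigma_t)$. The map that sends $t$ to the type of $g(\sigma_t)$ is a homomorphism. ∎

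## 3. Patterns and words

Fix a well-order $K$ and a linear order $L$. Form the ordered sums
$$W=\{\underline0<\underline1<\underline2<\cdots\}+K,\qquad S=W+L.$$
The elements of $S$ are called *scales*. The initial segment $W$ is a well-order. We do not assume that $L$ is one.

A *pattern* is either

- a *leaf* $+_s$ or $-_s$, with $s\in K+L$, or
- a *list* $[x_1,\dots,x_k]$ of patterns, called its *entries*, with $k\ge1$.

We regard a pattern $x$ as a finite tree whose root has depth $0$. Let $|x|$ be its number of nodes. Let $\operatorname{sc}(x)$ consist of the scales of its leaves, together with all $\underline d$ such that a list occurs in $x$ at depth $d$.

Define $x\preceq y$ recursively:

- Two leaves satisfy $\delta_s\preceq\delta'_t$ iff $\delta=\delta'$ and $s\le t$.
- If $x$ is a leaf and $y$ a list, then $x\preceq y$ iff $x\preceq y'$ for some entry $y'$ of $y$.
- If $x$ is a list and $y$ a leaf, then $x\preceq y$ iff $x'\preceq y$ for every entry $x'$ of $x$.
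- If both are lists, then $x\preceq y$ iff for every entry $x'$ of $x$ there is an entry $y'$ of $y$ with $x'\preceq y'$.

This is the usual order on hereditarily finite sets from the theory of better quasi-orders. An immediate induction gives:
$$\text{if }x\preceq y,\text{ then every leaf of }x\text{ is }\preceq\text{ some leaf of }y. \tag{2}$$

An *assignment* $\nu$ maps finitely many scales to positive integers. It turns patterns into words over $\{+,-\}$:
$$w_d^\nu(\delta_s)=\delta^{\nu(s)},\qquad
w_d^\nu([x_1,\dots,x_k])=\bigl(w^\nu_{d+1}(x_1)\cdots w^\nu_{d+1}(x_k)\bigr)^{\nu(\underline d)}.$$
The word inside the large parentheses is the *period*. We write $w^\nu(x)$ for $w_0^\nu(x)$. It is defined whenever $\operatorname{sc}(x)\subseteq\operatorname{dom}\nu$.

By *subword* we mean a subsequence, not necessarily contiguous. We use the following counting step for nonempty words $u$:
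$$\text{if }u^n\text{ is a subword of }v_1\cdots v_k\text{ and }n\ge k,\text{ then }u\text{ is a subword of some }v_j. \tag{3}$$
Indeed, each of the $k-1$ boundaries splits at most one copy of $u$.

**Lemma 3.1.** *Let $x,y$ be lists and let $B\ge|y|$. Let $\nu$ and $\mu$ be assignments defined on $\operatorname{sc}(x)$ and $\operatorname{sc}(y)$, respectively. Assume that for each $s\in\operatorname{sc}(x)$ there is an integer $m_s\ge1$ such that*
$$\nu(s)>B\,m_s^B\qquad\text{and}\qquad \mu(t)\le m_s\ \text{ for all }t\in\operatorname{sc}(y)\text{ with }t<s.$$
*If the period of $w^\nu(x)$ is a subword of $w^\mu(y)$, then $x\preceq y$.*

*Proof.* Let $x'$ and $y'$ occur in $x$ and $y$ at the same depth $d$, with $x'$ a list. Assume that the period of $w_d^\nu(x')$ is a subword of $w_d^\mu(y')$. We prove $x'\preceq y'$ by induction on $|x'|$.

First let $\delta_s$ be any leaf of $x'$. The period contains at least $\nu(s)$ letters $\delta$. Suppose that every leaf of $y'$ with sign $\delta$ has scale below $s$. Each such leaf $\delta_t$ contributes to $w_d^\mu(y')$ a number of letters equal to $\mu(t)$ times fewer than $B$ factors of the form $\mu(\underline j)$. All the scales involved are below $s$, so this number is at most $m_s^B$. Hence $w_d^\mu(y')$ has at most $Bm_s^B<\nu(s)$ letters $\delta$, a contradiction.

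So every leaf of $x'$ is $\preceq$ some leaf of $y'$. If $y'$ is itself a leaf, this gives $x'\preceq y'$.

Suppose that $y'$ is a list, and let $x''$ be an entry of $x'$. If $x''$ is a leaf, then it is $\preceq$ some leaf of $y'$, and hence $\preceq$ some entry of $y'$.

If $x''$ is a list, put $s=\underline{d+1}$. The word $w^\nu_{d+1}(x'')$ consists of $\nu(s)$ periods and is a subword of $w_d^\mu(y')$. The latter is a concatenation of at most
$$B\mu(\underline d)\le Bm_s<\nu(s)$$
words of the form $w^\mu_{d+1}(y'')$, with $y''$ an entry of $y'$. By (3), one of these words contains a whole period. The induction hypothesis gives $x''\preceq y''$. ∎

## 4. The main construction

**Definition 4.1.** A *coding of $L$ over $K$* is a function $c$ that assigns a list to each element of $L$ and has the following properties.

- **(C1)** Every leaf of $c(a)$ has scale less than $a$, and some leaf of $c(a)$ has sign $+$.
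- **(C2)** Every $a\in L$ lies in a finite closed set. Here $F\subseteq S$ is *closed* if $\operatorname{sc}(c(b))\subseteq F$ for all $b\in F\cap L$.
- **(C3)** If $c(a)\preceq c(b)$, then $a\le b$.

**Theorem 4.2** ($\mathsf{ACA}_0$). *Suppose that $L$ has a coding over a well-order $K$. Then there is a family $(T_a)_{a\in L}$ of signed trees such that $a\le b$ whenever there is a homomorphism $T_a\to T_b$. Consequently, FRA implies that $L$ is a well-order.*

*Proof.* The last sentence follows from the rest. If $a_0>a_1>\cdots$ in $L$, then by Lemma 2.1 the orders $\operatorname{lin}(T_{a_n})$ contradict FRA.

**The trees.** Let $F_a$ be the least closed set containing $a$. It is finite by (C2). Its maximum is $a$ by (C1). Its minimum is $\underline0$, because $c(a)$ is a list.

An *$a$-state* is a triple $(s,\nu,z)$. Here $s\in F_a$ is the *scale* of the state, and $\nu$ is an assignment with domain $\{t\in F_a:t<s\}$. The third component and the sign of the state are as follows.

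- If $s\in W$, then $z$ is a finite subset of $\{t\in W:t<s\}$. The state has sign $-$.
- If $s\in L$, then $z$ is a position in the word $w^\nu(c(s))$. The sign of the state is the letter at that position. This word is defined because $F_a$ is closed and (C1) holds.

Put $(s,\nu,z)\sqsubset(s',\nu',z')$ if $\nu\subseteq\nu'$ and one of the following holds:

- $s<s'$;
- $s=s'\in W$ and $z'<z$ in $2^W$;
- $s=s'\in L$ and $z'$ is a later position than $z$.

This is a strict partial order. It has no infinite increasing sequence. Along such a sequence $s$ would eventually be constant, and so would $\nu$. The third components would then descend forever in $2^W$ or advance forever in a finite word.

Let $T_a$ be the tree of finite $\sqsubset$-increasing sequences of $a$-states. A nonempty sequence has the sign of its last state, and the root has sign $-$. Then $T_a$ is a signed tree, and the family $(T_a)_{a\in L}$ exists by arithmetical comprehension.

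**Replies.** Let $h:T_a\to T_b$ be a homomorphism. If $\pi\in T_a$ is nonempty, so is $h(\pi)$. Call the last state of $h(\pi)$ the *reply* $r(\pi)$. It is a $b$-state with the same sign as $\pi$. For nonempty $\pi\subsetneq\pi'$ we have $r(\pi)\sqsubset r(\pi')$. Thus, as $\pi$ grows, the scale of the reply never decreases and its assignment only gets extended.

Fix $B$ with $B\ge|F_b|$ and $B\ge|c(t)|$ for all $t\in F_b\cap L$. List $F_a$ as
$$\underline0=s_0<s_1<\dots<s_k=a.$$
We construct nonempty nodes $\pi_0\subsetneq\dots\subsetneq\pi_k$ of $T_a$ and numbers $\nu(s_0),\dots,\nu(s_k)$. Write $\nu_i$ for the restriction of $\nu$ to $\{s_0,\dots,s_{i-1}\}$, and write $r(\pi_i)=(t_i,\mu_i,z_i)$. We require:

- **(i)** the last state of $\pi_i$ has scale $s_i$ and assignment $\nu_i$;
- **(ii)** $t_i\ge s_i$;
- **(iii)** $\nu(s_i)=Bm_i^B+1$, where $m_i=\max(\{1\}\cup\operatorname{ran}\mu_i)$.

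This will finish the proof, since (ii) gives $a=s_k\le t_k\le b$.

Condition (iii) defines $\nu(s_i)$ once $\pi_i$ has been chosen, so only (i) and (ii) need attention. Let $\pi_0$ consist of the single state $(\underline0,\emptyset,\emptyset)$. Condition (ii) holds because $\underline 0$ is the least scale. Now let $i>0$ and put $s=s_i$.

**Case 1: $s\in W$.** For a $b$-state $p=(t,\mu,z)$ with $t<s$, put
$$D(p)=\{u\in F_b:t<u<s\}\cup z.$$
This is a finite set of elements of $W$ below $s$.

If $p\sqsubset p'$ and both have scale below $s$, then $D(p')<D(p)$ in $2^W$. This is clear when the scales agree. If $p'$ has the larger scale $t'$, then $t'$ belongs to $D(p)$ but not to $D(p')$, and the two sets agree above $t'$.

Start with $\pi=\pi_{i-1}$. As long as $r(\pi)$ has scale below $s$, append the state
$$(s,\ \nu_i,\ D(r(\pi)))$$
to $\pi$. The successive third components decrease, so each step produces a node of $T_a$. As $2^W$ is a well-order, the process stops. At that point the reply has scale at least $s$. If no state was appended, append $(s,\nu_i,\emptyset)$. The resulting node $\pi_i$ satisfies (i) and (ii).

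**Case 2: $s\in L$.** Extend $\pi_{i-1}$ one state at a time by all the states $(s,\nu_i,z)$, where $z$ runs through the positions of $w^{\nu_i}(c(s))$ in order. Let $\pi_i$ be the result. Then (i) holds.

The replies to these extensions form a $\sqsubset$-increasing sequence whose signs spell $w^{\nu_i}(c(s))$. This word has $\nu(\underline0)>B$ periods, and the scale of the replies changes fewer than $B$ times. So throughout some period all replies have the same scale $t$, and hence the same assignment $\mu$.

By (C1) the period contains a letter $+$. States with scale in $W$ have sign $-$, so $t\in L$. The period of $w^{\nu_i}(c(s))$ is therefore a subword of $w^\mu(c(t))$.

We check the remaining hypothesis of Lemma 3.1. Every element of $\operatorname{sc}(c(s))$ is $s_j$ for some $j<i$. The reply $r(\pi_j)$ precedes the replies just considered, so $\mu_j\subseteq\mu$. By (ii) for $j$, the domain of $\mu_j$ contains every element of $F_b$ below $s_j$. Hence $\mu(u)\le m_j$ for all $u\in\operatorname{sc}(c(t))$ with $u<s_j$. By (iii), $\nu(s_j)>Bm_j^B$.

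Lemma 3.1 gives $c(s)\preceq c(t)$. By (C3), $s\le t\le t_i$. This is (ii). ∎

## 5. Coding the Bachmann–Howard notations

### The notation system

Fix a well-order $X$. We recall $\vartheta_X$ from [13, §2.1]. Its terms are:

- the term $0$;
- the *$\varepsilon$-terms* $\Omega$, $E_u$ for $u\in X$, and $\vartheta\alpha$ for any term $\alpha$;
- the *sums* $\omega^{\alpha_1}+\dots+\omega^{\alpha_n}$, where $n\ge1$ and $\alpha_1\ge\dots\ge\alpha_n$, and where $\alpha_1$ is not an $\varepsilon$-term if $n=1$.

For a sum $\alpha$, we always write $\alpha_1,\alpha_2,\dots$ for its exponents. Put $0^*=\Omega^*=E_u^*=0$ and $(\vartheta\alpha)^*=\vartheta\alpha$. For a sum, put $\alpha^*=\max_i\alpha_i^*$.

The terms are linearly ordered by the following rules.

- **(O1)** The term $0$ is least. We have $\vartheta\alpha<\Omega<E_u$, and $E_u<E_v$ for $u<v$.
- **(O2)** Sums are compared lexicographically by their sequences of exponents. A proper initial segment is smaller.
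- **(O3)** Let $\alpha$ be a sum and $\eta$ an $\varepsilon$-term. Then $\alpha<\eta$ if $\alpha_1<\eta$, and $\eta<\alpha$ if $\eta\le\alpha_1$.
- **(O4)** We have $\vartheta\alpha<\vartheta\beta$ if $\alpha<\beta$ and $\alpha^*<\vartheta\beta$. We also have $\vartheta\alpha<\vartheta\beta$ if $\vartheta\alpha\le\beta^*$.

Let $L$ be the set of terms below $\Omega$. For each term $\alpha$, define a finite nonempty set $P(\alpha)\subseteq L$ by
$$P(\alpha)=\begin{cases}\{\alpha\}&\text{if }\alpha<\Omega,\\ \{0\}&\text{if }\alpha=\Omega\text{ or }\alpha=E_u,\\ \bigcup_iP(\alpha_i)&\text{if }\alpha>\Omega\text{ is a sum.}\end{cases}$$

**Lemma 5.1.**

*(a) Every exponent of a sum $\alpha$ is less than $\alpha$.*

*(b) $\max P(\alpha)<\vartheta\alpha$.*

*(c) If $\alpha\le\beta$ and $\max P(\alpha)\le\max P(\beta)$, then $\vartheta\alpha\le\vartheta\beta$.*

*Proof.* (a) We show $\alpha_1<\alpha$ by induction on the length of $\alpha$. If $\alpha_1$ is $0$ or an $\varepsilon$-term, use (O1) or (O3). If $\alpha_1$ is a sum, its leading exponent is less than $\alpha_1$ by induction, so (O2) applies.

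For (b) and (c), we first show by induction on the length of $\alpha$ that
$$\alpha^*<\vartheta\beta\iff\max P(\alpha)<\vartheta\beta. \tag{4}$$
This is immediate for $0$ and for $\varepsilon$-terms. For sums above $\Omega$ it follows directly from the induction hypothesis. If $\alpha<\Omega$ is a sum, its exponents are below $\Omega$ by (a). By induction, $\alpha^*<\vartheta\beta$ then holds iff $\alpha_i<\vartheta\beta$ for all $i$. By (O3), this holds iff $\alpha<\vartheta\beta$.

(b) The term $\alpha^*$ is $0$ or has the form $\vartheta\gamma$. So $\alpha^*<\vartheta\alpha$, by (O1) or the second clause of (O4). Now apply (4).

(c) We may assume $\alpha<\beta$. By (b) and (4), $\alpha^*<\vartheta\beta$. Now apply (O4). ∎

### Heights

Add a new least element $\bot$ to $X$. Order $R=(\{\bot\}\cup X)\times\mathbb N$ lexicographically, with the first coordinate most significant. Define $\rho:\vartheta_X\to R$ by
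$$\rho(\alpha)=(\bot,0)\ \text{ for }\alpha<\Omega,\qquad \rho(\Omega)=(\bot,1),\qquad \rho(E_u)=(u,0).$$
If $\alpha>\Omega$ is a sum, then $\alpha_1\ge\Omega$ by (O3). In this case, obtain $\rho(\alpha)$ by adding $1$ to the second coordinate of $\rho(\alpha_1)$.

**Lemma 5.2.** *If $\alpha\le\beta$, then $\rho(\alpha)\le\rho(\beta)$. Consequently $\rho(\alpha_i)<\rho(\alpha)$ for every exponent $\alpha_i$ of a sum $\alpha>\Omega$.*

*Proof.* Use induction on the combined length of $\alpha$ and $\beta$. We may assume $\Omega\le\alpha<\beta$.

If both are $\varepsilon$-terms, the claim is clear. If both are sums, then $\alpha_1\le\beta_1$ and the induction hypothesis applies. If only $\beta$ is a sum, then $\alpha\le\beta_1$ by (O3), so $\rho(\alpha)\le\rho(\beta_1)<\rho(\beta)$.

If only $\alpha$ is a sum, then $\beta=E_v$ for some $v$. Follow leading exponents from $\alpha$ until an $\varepsilon$-term $\eta\ge\Omega$ is reached. By Lemma 5.1(a), $\eta<E_v$. So the first coordinate of $\rho(\eta)$, which is also that of $\rho(\alpha)$, is less than $v$. ∎

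### Patterns for arbitrary terms

Let $K=R\times\mathbb N$, again ordered lexicographically. This is a well-order. We now use the patterns of Section 3 for this $K$ and $L$. The idea of reflecting Cantor normal forms in hereditarily finite sets comes from Freund [3].

For each term $\alpha$, define a list $e(\alpha)$ as follows, where $r=\rho(\alpha)$:
$$e(\alpha)=\begin{cases}
[\,+_\alpha,\ -_{(r,0)}\,]&\text{if }\alpha<\Omega,\\[2pt]
[\,+_0,\ -_{(r,0)}\,]&\text{if }\alpha=\Omega\text{ or }\alpha=E_u,\\[2pt]
\bigl[\,[e(\alpha_1),-_{(r,1)}],\dots,[e(\alpha_n),-_{(r,n)}]\,\bigr]&\text{if }\alpha=\omega^{\alpha_1}+\dots+\omega^{\alpha_n}>\Omega.
\end{cases}$$
The subscript of $+_0$ is the term $0\in L$. By induction and Lemma 5.2, these lists have two properties:

- The scales of the positive leaves of $e(\alpha)$ are exactly the elements of $P(\alpha)$. In particular, there is a positive leaf.
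- The negative leaves have scales in $K$, and the largest $R$-coordinate among these scales is $\rho(\alpha)$.

**Lemma 5.3.** *If $e(\alpha)\preceq e(\beta)$, then $\alpha\le\beta$.*

*Proof.* Use induction on the length of $\alpha$. Applying (2) to the negative leaves gives $\rho(\alpha)\le\rho(\beta)$. If this inequality is strict, then $\alpha<\beta$ by Lemma 5.2. So assume $\rho(\alpha)=\rho(\beta)=r$.

If $r=(\bot,0)$, both terms are below $\Omega$, and the positive leaves give $\alpha\le\beta$. If $r$ is $(\bot,1)$ or $(u,0)$ with $u\in X$, then only one term has height $r$, so $\alpha=\beta$.

Otherwise $\alpha$ and $\beta$ are sums above $\Omega$, say with $n$ and $m$ exponents. For each $i\le n$ there is $j\le m$ with
$$[e(\alpha_i),-_{(r,i)}]\preceq[e(\beta_j),-_{(r,j)}].$$
Since $\rho(\beta_j)<r$, we have $-_{(r,i)}\not\preceq e(\beta_j)$ by (2). So $-_{(r,i)}\preceq-_{(r,j)}$, which means $i\le j$.

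Since $e(\alpha_i)$ has a positive leaf, $e(\alpha_i)\not\preceq-_{(r,j)}$. So $e(\alpha_i)\preceq e(\beta_j)$. By induction, $\alpha_i\le\beta_j\le\beta_i$.

Thus $n\le m$, and $\alpha_i\le\beta_i$ for all $i\le n$. By (O2), $\alpha\le\beta$. ∎

### The coding of $L$

In $K$, put $\kappa_i=((\bot,0),i)$ and $\lambda=((\bot,1),0)$. Then $\kappa_0<\kappa_1<\dots<\lambda$. Define $c$ on $L$ by
$$\begin{aligned}
c(0)&=[\,+_{\kappa_0}\,],\\
c(\omega^{a_1}+\dots+\omega^{a_n})&=\bigl[\,[+_{a_1},-_{\kappa_1}],\dots,[+_{a_n},-_{\kappa_n}]\,\bigr],\\
c(\vartheta\alpha)&=[\,e(\alpha),\ -_\lambda\,].
\end{aligned}$$

**Lemma 5.4.** *The function $c$ is a coding of $L$ over $K$.*

*Proof.* Every $c(a)$ has a positive leaf. Its scales in $K$ are below all of $L$, and its scales in $L$ are below $a$ by Lemma 5.1(a) and (b). This proves (C1).

Every element of $\operatorname{sc}(c(a))\cap L$ is $0$ or a subterm of $a$. So closing $\{a\}$ adds only finitely many elements of $L$, and hence only finitely many scales. This proves (C2).

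For (C3), suppose $c(a)\preceq c(b)$. We may assume $a\ne0$. Then $c(a)$ has a negative leaf, so $b\ne0$ by (2). There are four cases.

- *Both $a$ and $b$ are sums.* For each $i$ there is $j$ with $[+_{a_i},-_{\kappa_i}]\preceq[+_{b_j},-_{\kappa_j}]$. Then $i\le j$ and $a_i\le b_j\le b_i$. By (O2), $a\le b$.
- *$a$ is a sum and $b=\vartheta\beta$.* By (2) and Lemma 5.1(b), $a_1\le\max P(\beta)<b$. By (O3), $a<b$.
- *$a=\vartheta\alpha$ and $b$ is a sum.* This contradicts (2), since $-_\lambda$ is not $\preceq$ any leaf of $c(b)$.
- *$a=\vartheta\alpha$ and $b=\vartheta\beta$.* Since $e(\alpha)$ has a positive leaf, $e(\alpha)\not\preceq-_\lambda$. Hence $e(\alpha)\preceq e(\beta)$. Lemma 5.3 gives $\alpha\le\beta$, and (2) gives $\max P(\alpha)\le\max P(\beta)$. By Lemma 5.1(c), $a\le b$. ∎

## 6. Proofs of the main results

**Proof of Theorem A.** By [15, 6], FRA implies $\mathsf{ACA}_0$ over $\mathsf{RCA}_0$, so Sections 2–5 are available. Let $X$ be a well-order, and let $K$ and $L$ be as in Section 5. By Lemma 5.4 and Theorem 4.2, $L$ is a well-order.

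It follows that $K'=K+L$ is a well-order. Let $L'$ be a disjoint copy of the whole of $\vartheta_X$. Regard the leaves of each $e(\alpha)$ as having their scales in $K'$; this does not change $\preceq$. Then $e$ is a coding of $L'$ over $K'$. Conditions (C1) and (C2) hold because $e(\alpha)$ has a positive leaf and uses no scale from $L'$. Condition (C3) is Lemma 5.3. A second application of Theorem 4.2 shows that $\vartheta_X$ is a well-order. ∎

**Proof of Corollary B.** Rathjen and Valencia Vizcaíno [13, Theorem 1.7] proved that the following are equivalent over $\mathsf{RCA}_0$:

- $\vartheta_X$ is a well-order for every well-order $X$;
- every set lies in a countable coded $\omega$-model of $\mathsf{BI}$.

Together with Theorem A, this gives part 1.

For part 2 we use Friedman's $\omega$-model incompleteness theorem [16, VIII.5.6]. It says that a recursive theory extending $\mathsf{ACA}_0$ that has a countable $\omega$-model also has one that contains no countable coded $\omega$-model of the theory. Apply this to $\mathsf{BI}$. By part 1, FRA fails in the resulting model. That model satisfies $\mathsf{ATR}_0$. ∎

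**Proof of Theorem C.** We argue in ordinary set theory. Take $X=\emptyset$. Then $L$ is the standard notation system for the Bachmann–Howard ordinal [14]. By Lemma 2.1, Theorem 4.2 and Lemma 5.4, if $\operatorname{lin}(T_a)$ embeds into $\operatorname{lin}(T_b)$, then $a\le b$. So descending sequences in $L$ yield bad sequences of linear orders, that is, sequences in which no term embeds into a later one.

The maximal order type of a well-quasi-order is the rank of its tree of finite bad sequences. It therefore remains to bound the Hausdorff rank of $\operatorname{lin}(T_a)$.

Here $W$ has order type $\omega^2$. For $s\in W$, the finite sets of scales below $s$ have order type $2^s<2^{\omega^2}=\omega^\omega$. Write $F_a=\{s_0<\dots<s_k\}$. Choose an infinite $\gamma<\omega^\omega$ with $2^s\le\gamma$ for all $s\in F_a\cap W$.

To a state $(s_i,\nu,z)$ assign the ordinal $\gamma\cdot(k-i)+\xi$. Here $\xi$ is the rank of $z$ in $2^W$ if $s_i\in W$, and the number of letters after position $z$ if $s_i\in L$. These ordinals strictly decrease along $\sqsubset$. So $T_a$ has rank at most $\gamma\cdot(k+1)$.

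The order $\operatorname{lin}(T_a)$ is built from points by $\omega$-sums and $\omega^*$-sums along $T_a$. It is therefore scattered, with Hausdorff rank at most $\gamma\cdot(k+1)+1<\omega^\omega$. ∎

## 7. Consequences and the remaining gap

The conclusion of Corollary B(1) is equivalent over $\mathsf{ACA}_0$ to Freund's principle $\Pi^1_1\text{-}\mathsf{CA}^\varepsilon$ and to the arithmetical leftmost path principle; see [4, §2] and [17]. Combining this with Freund's upper bound gives, over $\mathsf{ACA}_0$,
$$\Pi^1_1\text{-}\mathsf{CA}^\Gamma\ \Longrightarrow\ \mathrm{FRA}\ \Longrightarrow\ \Pi^1_1\text{-}\mathsf{CA}^\varepsilon.$$
Both outer principles say that every set lies in an $\omega$-model in which its hyperjump exists. They differ only in whether that model must satisfy $\mathsf{ATR}_0$ or $\mathsf{ACA}_0$. Towsner [18] derived Kruskal's tree theorem from a fragment of the arithmetical leftmost path principle, so FRA also implies Kruskal's theorem.

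Each of the following statements implies FRA over a subtheory of $\mathsf{BI}$. By Corollary B, none is provable in $\mathsf{BI}$, and hence none is provable in $\mathsf{ATR}_0$.

- Jullien's classification of the extendible countable linear orders [10].
- Every countable scattered linear order is equimorphic to a finite sum of indecomposable ones [10].
- The three-element antichain is a $\Delta^0_2$-better quasi-order [12].

We have not determined the exact strength of FRA. In terms of well-ordering principles, it now lies between $X\mapsto\vartheta(\varepsilon_{\Omega+X})$ and $X\mapsto\psi(\Gamma_{\Omega+X})$.
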